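\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\E}{\mathbf E}
\newcommand{\p}{\mathbf P}
\newcommand{\LL}{\mathbf L}
\newcommand{\A}{\mathbb A}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\sT}{\mathsf T}
\newcommand{\sG}{\mathsf G}
\newcommand{\m}{\mathfrak m}
\newcommand{\cc}{\mathbf c}

\begin{document}

\title{Baby universes of the LQG metric at the $\cc=1$ barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

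\begin{abstract}
We describe the transition of the Liouville quantum gravity (LQG) metric from a continuous metric to one with infinite ends, as the central charge $\cc$ passes above $1$. We show that as $\cc\downarrow1$ the ends, marked by the length of the shortest loop around them, converge to a Poisson process whose intensity is the critical LQG measure. The normalizing length is comparable to $\exp(-\pi\xi\sqrt{6/(\cc-1)})$. Each Poisson point is a cluster of ends. We show that the baby universe on which a cluster first splits converges to a critical quantum sphere, and that the number of branches leaving it equals $k$ with limiting probability $1/(k(k-1))$. Finally, we show that the supercritical metric at resolution $\delta$ converges locally uniformly to the critical metric if and only if $\delta$ is much larger than the normalizing length.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
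\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $h$ be a whole-plane Gaussian free field (GFF) whose average over the unit circle is zero. For $\xi>0$, the LQG metric $D^\xi=D_h^\xi$ is the renormalized length metric with weight $e^{\xi h}$. Its existence and uniqueness were proved in \cite{GM,DG1,DG2}. We normalize it so that $D^\xi(0,1)$ has median $1$. The metric scales with an exponent $Q=Q(\xi)$, which is continuous and decreasing in $\xi$, and its central charge is $\cc=25-6Q^2$.

There is a phase transition at $\cc=1$, that is, at $Q=2$ and $\xi=\xi_c=2/d_2$. Here $d_2\in(4,5)$ is the value at $\gamma=2$ of the LQG dimension exponent. For $\xi\le\xi_c$ the metric induces the Euclidean topology, the critical case being due to Ding and Gwynne \cite{DG3}. For $\xi>\xi_c$ there is a dense set of singular points, which lie at infinite distance from all other points.

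The dependence on $\xi$ was studied by Kavvadias. He proved continuity in the local uniform topology on $[0,\xi_c)$ in \cite{K1}, and from below at $\xi_c$ in \cite{K2}. For $\xi\geq\xi_c$, \cite{K1} gives continuity in the lower semicontinuous topology, provided that subsequential limits satisfy the triangle inequality. That topology cannot see the transition, because it ignores everything that lies behind a short loop. This leaves open the question of what the surface looks like just above $\cc=1$.

In the physics literature the $\cc=1$ barrier is attributed to the proliferation of \emph{baby universes}, regions joined to the rest of the surface by a thin neck (see \cite{JM}). David \cite{Dav} argued from the renormalization group that the new phase is visible only in a region which is exponentially small as $\cc\downarrow1$. Rigorous work on discrete models above the barrier includes \cite{GHPR,AG,BGS}. Here we obtain limit theorems for the necks and for the baby universes of the LQG metric itself.

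\subsection{Main results}
For $\xi>\xi_c$ we set
\[
\omega:=\sqrt{4-Q^2}=\sqrt{(\cc-1)/6}.
\]
Let $\mu=\mu_h$ be the critical ($\gamma=2$) LQG measure \cite{DRSV1,DRSV2}, with any fixed normalization.

\begin{defn}
A path \emph{surrounds} $z$ if $z$ lies in a bounded component of its complement. The \emph{girth} $N(z)=N^\xi(z)$ is the infimum of the $D^\xi$-lengths of the paths which surround $z$. We call $z$ an \emph{end} if $N(z)>0$.
\end{defn}

Thus $N(z)$ is the width of the narrowest neck between $z$ and the rest of the surface. The function $N$ is upper semicontinuous. Recall that $f_n\to f$ in the \emph{lower semicontinuous topology} if $\liminf f_n(z_n)\ge f(z)$ whenever $z_n\to z$, and if for each $z$ there are $z_n\to z$ with $f_n(z_n)\to f(z)$. Upper semicontinuous functions are said to converge if their negatives converge in this sense.

\begin{theorem}\label{thm:poisson}
There are constants $\m(\xi)$ and $C>1$ with
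\[
C^{-1}e^{-\pi\xi/\omega}\le\m(\xi)\le Ce^{-\pi\xi/\omega}
\]
for $\xi$ close to $\xi_c$, such that $(h,N^\xi/\m(\xi))$ converges in law to $(h,N^*)$ as $\xi\downarrow\xi_c$. Here $N^*$ vanishes outside a countable set, and given $h$ the points $(z,N^*(z))$ with $N^*(z)>0$ form a Poisson process with intensity
\[
\mu(dz)\otimes d_2\,x^{-d_2-1}dx .
\]
\end{theorem}

For example, the largest girth in a disk $U$ is at most $x\m(\xi)$ with limiting probability $\E\exp(-x^{-d_2}\mu(U))$.

Each Poisson point comes from a cluster of ends of vanishing Euclidean size. Our second result describes this cluster. We use the \emph{unit area critical quantum sphere}, the $\gamma=2$ case of the surface in \cite{DMS}. To define it, let $\mathbf W$ be a two-sided three-dimensional Brownian motion. Take the field on $\C$ whose average over $\partial B_{e^{-t}}(0)$ is $2t-|\mathbf W_t|$, and whose lateral part (Section~\ref{sec:gff}) is that of an independent GFF. Then add the constant which makes its critical area equal to $1$.

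Given a field $\psi$ and a compact set $S$ with at least two points, let $\overline{B_r(o)}$ be the smallest closed disk containing $S$. The \emph{normalization} of $(\psi,S)$ is $(\psi(o+r\,\cdot)+Q\log r,\,(S-o)/r)$.

\begin{theorem}\label{thm:sphere}
Fix $\lambda>0$ and set
\[
\cE:=\{z\in\overline{B_{1/2}(0)}:N^\xi(z)\ge\lambda^{-1/d_2}\m(\xi)\}.
\]
Let $\cA_M$ be the event that $\cE$ is non-empty and lies in a closed disk of radius $e^{-M}$. Condition on $\cA_M$, let $\xi\downarrow\xi_c$, and then let $M\to\infty$. Then $\cE$ has at least two points with probability tending to $1$, and the normalization of $(h,\cE)$ converges in law to the normalization (with $Q=2$) of the following pair $(\psi,S)$.
\begin{enumerate}[(i)]
\item Sample $k\ge2$ with probability $\frac1{k(k-1)}$.
\item Given $k$, sample $a$ from the Gamma law with shape $k-1$ and rate $\lambda$. Let $\psi$ be an independent unit area critical quantum sphere plus $\frac12\log a$.
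\item Let $S$ consist of $k$ independent samples from $\mu_\psi/a$.
\end{enumerate}
The topology is that of distributions for the field, and the Hausdorff topology for the set.
\end{theorem}

By Theorem~\ref{thm:poisson}, $\p[\cA_M]$ tends to the probability that there is exactly one Poisson point, which is positive. The normalization includes the coordinate change term $Q\log r$, so it does not change the LQG size of the surface. Theorem~\ref{thm:sphere} therefore exhibits a macroscopic critical sphere behind an exponentially thin neck. It carries further ends, which it receives according to the same Poisson rule as the original surface.

Our last result identifies the resolution at which the transition becomes visible. For $\delta>0$, let $D^{\xi,\delta}(z,w)$ be the infimum of $D^\xi(P,P')$ over paths $P,P'$ of length at most $\delta$ which surround $z,w$ respectively. As usual, $\inf\emptyset=\infty$.

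\begin{theorem}\label{thm:threshold}
Let $\xi_n\downarrow\xi_c$ and $\delta_n\to0$. Then $D^{\xi_n,\delta_n}\to D^{\xi_c}$ locally uniformly in probability if and only if $\delta_n/\m(\xi_n)\to\infty$.
\end{theorem}

The analogous problem for branching Brownian motion with absorption is well understood. The width $\pi/\omega$ and the use of a sine function come from \cite{DS,BBS1}. The law $1/(k(k-1))$ is the offspring law of the prolific individuals in Neveu's branching process \cite{BFM}, a process which appears in \cite{BBS2}. Poisson limits directed by the critical measure are known for the maxima of the discrete GFF \cite{BL}. We do not prove that $e^{\pi\xi/\omega}\m(\xi)$ converges, and we describe only the first splitting of a cluster.

\subsection{Outline}
The circumference of the surface at distance $e^{-t}$ from $z$ is roughly $e^{\xi X_t(z)}$, where $X_t(z)=h_{e^{-t}}(z)-Qt$. An end of girth $e^{-\xi L}$ is thus roughly a point at which $X$ stays above $-L$ forever. The expected number of boxes for which $X$ stays in a strip of width $\ell$ grows at rate $\frac12(\omega^2-\pi^2/\ell^2)$, so the critical width is $\pi/\omega$. The difficulty is that the metric deviates from $e^{\xi X_t}$ by an unbounded random factor at each of about $\omega^{-3}$ relevant scales, while we can lose only a constant overall.

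Section~\ref{sec:prelim} collects background. In Section~\ref{sec:uniform} we verify the triangle inequality hypothesis of \cite{K1} at $\xi_c$ and deduce uniform moment bounds. In Section~\ref{sec:upper} we absorb the random factors into a strip with soft walls and bound its Green's function. Section~\ref{sec:lower} gives the matching lower bound.

In Section~\ref{sec:poisson} we prove Theorem~\ref{thm:poisson}. Any subsequential limit is exactly self-similar, and this forces its truncated intensity to be harmonic for killed Brownian motion. In Section~\ref{sec:sphere} we show that the field on the way out of a neck forgets its past, and prove Theorem~\ref{thm:sphere}. In Section~\ref{sec:threshold} we prove Theorem~\ref{thm:threshold}.

\subsection{Notation}
We write $\A_{r,r'}(z)=B_{r'}(z)\setminus\overline{B_r(z)}$ and $x_+=\max(x,0)$. When the center of a ball or annulus is omitted, it is $0$. For an annulus $A$, $D(\text{around }A)$ is the infimal length of a path in $A$ which disconnects its two boundary circles, and $D(\text{across }A)$ is the distance between these circles. Let $\mathcal L_t=e^{-t-15/2}\Z^2$, and let $[z]_t$ be a nearest point of $\mathcal L_t$ to $z$, so that $|z-[z]_t|<e^{-t}/1000$.

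The parameter $\xi>\xi_c$ is always taken close enough to $\xi_c$; in particular $Q\ge7/4$. Constants $c,C$ never depend on $\xi$. Under $\E_x$, $B$ is a standard Brownian motion started from $x$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Gaussian free fields}\label{sec:gff}
Write $h_r(w)$ for the average of $h$ over $\partial B_r(w)$, and set $X_t(w)=h_{e^{-t}}(w)-Qt$. The \emph{radial process} $X_t(w)-h_1(w)$ is a Brownian motion with drift $-Q$. By Girsanov's theorem,
\begin{equation}\label{eq:girsanov}
e^{2t}\,\E\big[f(X|_{[0,t]})\,\big|\,X_0=x\big]=e^{\omega^2t/2}\,\E_x\big[f(B|_{[0,t]})\,e^{-Q(B_t-x)}\big].
\end{equation}
The \emph{lateral part} $h(w+e^{-t+i\theta})-h_{e^{-t}}(w)$ is independent of the radial process. Its Fourier modes in $\theta$ are independent stationary Ornstein--Uhlenbeck processes in $t$, with rates $1,2,\dots$. So it is Markov in $t$, and its restrictions to two half-lines at distance $u$ have maximal correlation $e^{-u}$.

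\begin{lemma}\label{lem:holder}
Let $I_1,\dots,I_n$ be intervals of length at least $1$ with disjoint interiors. If $E_k$ is determined by the lateral part on $I_k$, then $\p[\bigcap_kE_k]\le\prod_k\p[E_k]^{1/5}$.
\end{lemma}
\begin{proof}
Order the intervals. Linear functionals of the field on $I_j$ and on $I_k$ have correlation at most $e^{1-|j-k|}$. The joint covariance is therefore at most $1+2\sum_{i\ge0}e^{-i}<5$ times its block diagonal part. Under this condition, \cite[Theorem~1]{CDP} gives $\E\prod f_k\le\prod\|f_k\|_5$ for non-negative functions $f_k$ of the blocks. That theorem is finite dimensional, and it extends by martingale convergence.
\end{proof}

We also use a $\star$-scale invariant decomposition. Let $\mathsf k\geq0$ be smooth, radially non-increasing and supported in $B_{1/20}$, with $\int\mathsf k^2=1$. For a white noise $\mathsf W$ on $\R\times\C$, set
\[
\phi_t(z)=\int_0^t\!\!\int e^s\,\mathsf k(e^s(z-y))\,\mathsf W(ds,dy),\qquad\phi=\phi_\infty,\qquad\phi^{(t)}=\phi-\phi_t .
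\]
Let $\cF_t$ be generated by the noise on $(-\infty,t]\times\C$. Each $\phi_\cdot(z)$ is a standard Brownian motion. The field $\phi^{(t)}$ is independent of $\cF_t$, has range of dependence $e^{-t}/10$, and has the law of $\phi(e^t\cdot)$. A comparison of covariances shows that we can take $h=\phi+g$, where $g$ is smooth and is $\cF_0$-measurable up to an additive constant.

For $j\in\N$ let
\[
\Gamma_j(z)=e^{-j}\sup\{|\nabla(\phi_s-\phi_{j-1})(y)|:s\in[j-1,j],\ |y-z|\le5e^{-j}\}.
\]
These variables are i.i.d.\ with Gaussian tails. This remains true, uniformly in $a\in[0,3]$, after tilting by $e^{a\phi_t(z)-a^2t/2}$ with $t\geq j$. For $n\in\N$,
\begin{equation}\label{eq:osc}
\sup_{s\le n,\ |y-z|\le5e^{-n}}|\phi_s(y)-\phi_s(z)|\le5\sum_{j\le n}e^{j-n}\Gamma_j(z).
\end{equation}

Set $Y_t=\phi_t-2t$ and, for $\beta>0$,
\[
\mu_t^\beta(dz)=(\beta-Y_t(z))\,\one\{\textstyle\sup_{s\le t}Y_s(z)\le\beta\}\,e^{2Y_t(z)+2t}\,dz .
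\]
We use the following facts from \cite{DRSV1,DRSV2,Pow1,Pow2}, for bounded open $U$.
\begin{enumerate}[(a)]
\item A.s., $\sup_{t\geq0,z\in U}Y_t(z)<\infty$.
\item The measures $\mu_t^\beta$ converge weakly a.s., and their masses converge in $L^1$. On the event that the supremum in (a) is less than $\beta$, the limit on $U$ is a measure $\mu'$ which does not depend on $\beta$. It has no atoms and has full support.
\item We have $\mu_h=Ce^{2g}\mu'$. The same construction with circle averages in place of $\phi_t$ also gives a multiple of $\mu_h$. The mass $\mu_h(U)$ has finite moments of all orders in $(-\infty,1)$.
\end{enumerate}
Finally, \cite[Proposition~2.4]{DG3} and scaling give
\begin{equation}\label{eq:max}
\max_{w\in\mathcal L_k\cap U}h_{e^{-k-1/2}}(w)-2k\longrightarrow-\infty\quad\text{a.s.\ as }k\to\infty\text{ in }\N.
\end{equation}

\subsection{LQG metrics}
The metric $D^\xi_\psi$ is defined whenever $\psi$ is a GFF plus a continuous function. It is a length metric, and its internal metric on an open set is determined by the field on that set. Adding a continuous function $f$ multiplies the length element by $e^{\xi f}$. Moreover, $D_\psi(r\cdot+z,r\cdot+z)=D_{\psi(r\cdot+z)+Q\log r}$ a.s. See \cite{DG2}.

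We write $N_\psi^\rho(z)$ for the girth of $z$ with respect to $D_\psi$ when only paths in $B_\rho(z)$ are allowed. Our starting point is the following result.

\begin{theorem}[Kavvadias \cite{K1}]\label{thm:K}
Let $\xi_n\to\xi_c$.
\begin{enumerate}[(i)]
\item If $U$ is open and connected, and $K_1,K_2\subset U$ are disjoint continua which are not points, then the internal distance $D^{\xi_n}(K_1,K_2;U)$ is bounded in $L^p$ for every $p<\infty$.
\item The sequence $D^{\xi_n}$ is tight in the lower semicontinuous topology. If its limit in law along a subsequence a.s.\ satisfies the triangle inequality, then $D^{\xi_n}\to D^{\xi_c}$ in probability along that subsequence.
\end{enumerate}
\end{theorem}

Part (ii) is \cite[Theorem~1.6]{K1}. Part (i) is \cite[Proposition~7.1]{K1}, in which the parameter $M$ may be taken as large as we like. The normalization used there is comparable to ours by the proof of \cite[Theorem~1.6]{K1}. Since finitely many crossings produce a circuit, (i) also applies to distances around annuli.

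\section{Estimates which are uniform in $\xi$}\label{sec:uniform}

The goal of this section is to compare the metric with the radial process, uniformly as $\xi\downarrow\xi_c$. We measure the size of the surface at \emph{level} $t$ around $z$ by
\[
\sigma_t(z):=D(\text{around }\A_{0.4e^{-t},\,0.5e^{-t}}(z))+D(\text{across }\A_{0.4e^{-t},\,0.9e^{-t}}(z)).
\]
Clearly $\sigma_t(z)\ge N(z)$. The crossing at level $t$ meets the circuits at levels $t$ and $t-\frac12$.

\begin{proposition}\label{prop:R}
There are variables $R_t(w)\ge0$, determined by the lateral part around $w$ on $[t,t+1]$ and with a law that does not depend on $(t,w)$, such that the following holds. We have $\limsup_{\xi\downarrow\xi_c}\E e^{pR_t(w)}<\infty$ for every $p$. Moreover, if
\[
X^+_t(w):=\max_{[t,t+1]}X(w)+R_t(w),\qquad X^-_t(w):=\min_{[t,t+1]}X(w)-R_t(w),
\]
then for $|z-w|\le e^{-t}/100$,
\begin{equation}\label{eq:sandwich}
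\xi^{-1}\log\sigma_t(z)\ \text{ and }\ h_{e^{-t-1/2}}(z)-Q(t+\tfrac12)\ \text{ belong to }\ [X_t^-(w),X_t^+(w)].
\end{equation}
\end{proposition}

To construct $R_t(w)$, rescale the lateral part on $[t,t+1]$ to the annulus $\A_{1/e,1}$, and let $D'$ be its metric. Define $R_t(w)$ to be the sum of the following four terms:
\begin{itemize}
\item the constant $2$;
\item the largest absolute value of the average of this field over $\partial B_{e^{-1/2}}(z)$, for $|z|\le1/100$;
\item $\big(\xi^{-1}\log[D'(\text{around }\A_{0.42,0.48})+D'(\text{across }\A_{0.38,0.92})]\big)_+$;
\item $\big(-\xi^{-1}\log D'(\text{around }\A_{0.38,0.52})\big)_+$.
\end{itemize}
Then \eqref{eq:sandwich} follows from Weyl scaling. The upper bound on $\sigma_t$ needs only the first three terms. These have exponential moments by Theorem~\ref{thm:K}(i) and H\"older's inequality, because the field differs from a GFF by a continuous Gaussian function. The fourth term will be controlled by Lemma~\ref{lem:long}, for which we need the following.

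\begin{lemma}\label{lem:conv}
As $\xi\downarrow\xi_c$, $D^\xi\to D^{\xi_c}$ in probability in the lower semicontinuous topology.
\end{lemma}
\begin{proof}
Fix $y>0$, and let $X_t^+$ be defined with the first three terms only. By \eqref{eq:girsanov},
\[
e^{2t}\,\p[X_t^+(0)\ge-y]\le Ce^{\omega^2t/2}\,\E_0\big[e^{-QB_t-3(-y-B_t)_+}\big]\le Ce^{\omega^2t/2}e^{2y}t^{-1/2}.
\]
The function $h_1(\cdot)$ is locally bounded, and $h(w+\cdot)-h_1(w)$ has the law of $h$. A union bound over $\mathcal L_t$ thus gives levels $t_j\to\infty$ such that
\[
\limsup_{\xi\downarrow\xi_c}\p\big[\sup\nolimits_{z\in B_j}\sigma_{t_j}(z)>1/j\big]\le2^{-j}.
\]

Couple a subsequence so that $D^{\xi_n}\to D^*$ a.s. By Fatou's lemma and the Borel--Cantelli lemma, a.s.\ for every large $j$ there are infinitely many $n$ with $\sup_{B_j}\sigma_{t_j}\le1/j$. Given distinct $z_1,z_2,z_3$, choose $(u_n,v_n)\to(z_1,z_2)$ and $(v_n',w_n)\to(z_2,z_3)$ along which the distances converge to their $D^*$-values. For large $j$ and infinitely many $n$, all paths from $u_n$ to $v_n$ and from $v_n'$ to $w_n$ meet one circuit around $z_2$ of length at most $2/j$. Hence $D^*(z_1,z_3)\le D^*(z_1,z_2)+D^*(z_2,z_3)+2/j$. So $D^*$ satisfies the triangle inequality, and Theorem~\ref{thm:K}(ii) applies.
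\end{proof}

\begin{lemma}\label{lem:long}
Fix $r,\rho>0$, and let $\mathfrak d$ be the infimal length of a path in $B_\rho$ with Euclidean diameter at least $r$. Then $\limsup_{\xi\downarrow\xi_c}\E\,\mathfrak d^{-p}<\infty$ for every $p$. The same holds for $h$ plus a continuous Gaussian function.
\end{lemma}
\begin{proof}
We use the covering argument of \cite[Section~3]{DFGPS}. Since $D^{\xi_c}$ is a continuous metric, Lemma~\ref{lem:conv} shows that the event
\[
D(\text{across }\A_{u,2u}(w))\ge K^{-1}u^{\xi Q}e^{\xi h_u(w)}
\]
has probability as close to $1$ as we like, uniformly in $u$, $w$ and $\xi$ near $\xi_c$, if $K$ is large.

Fix $q>1$. We apply the near-independence of concentric annuli \cite[Lemma~3.1]{GMloc} and a Gaussian union bound. For suitable $K$, with probability $1-O(\epsilon^q)$, every point of $B_\rho$ lies in a ball $B_u(w)$ with $u\in[\epsilon^2,\epsilon]$ for which this event occurs and $|h_u(w)|\le C\sqrt q\log\epsilon^{-1}$. If $4\epsilon<r$, then every path in question crosses one of these annuli. Thus $\p[\mathfrak d<\epsilon^{C\sqrt q}]=O(\epsilon^q)$, and we let $q\to\infty$. The last claim follows from H\"older's inequality.
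\end{proof}

This completes the proof of Proposition~\ref{prop:R}. We record a consequence. Suppose that a path surrounds a point of $B_\rho$ and has maximal modulus in $[e^j,e^{j+1}]$, where $e^j\ge2\rho$. Then its diameter is at least $e^j/2$. By scaling, Lemma~\ref{lem:long} and a union bound over $j$, we get:
\begin{equation}\label{eq:macro}
\parbox{0.82\textwidth}{The infimal length of a path of diameter at least $r$ which surrounds a point of $B_\rho$ is bounded away from $0$ in probability as $\xi\downarrow\xi_c$.}
\end{equation}

\section{Tightness: upper bound}\label{sec:upper}

In this section we count the points whose radial process stays in a strip. Fix $t_0\in\{3,7/2\}$ and consider the levels $t\in\{t_0,t_0+1,\dots\}$. Let $A,L\in\R$ satisfy
\begin{equation}\label{eq:slack}
K_0\le\Delta:=\pi/\omega-A-L\le\pi/(4\omega),
\end{equation}
where $K_0$ is a large constant chosen in Lemma~\ref{lem:green}. Let $\cD_t^m(w)$ be the event that
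\begin{itemize}
\item $X_u^+(w)-h_1(w)\ge-L$ for all levels $u<t$, and
\item $X_u^-(w)-h_1(w)\le A$ for all but at most $m$ levels $u<t$.
\end{itemize}
By translation invariance it suffices to consider $w=0$, and we drop $w$ from the notation.

\begin{proposition}\label{prop:count}
Let $n_t(y)$ be the number of levels $u<t$ with $X_u^+\ge-y$.
\begin{enumerate}[(i)]
\item For $j\in\N$ and $y\ge-A$,
\[
\sum_te^{2t}\,\E\Big[\one_{\cD_t^0}\,\one\{X_t^+\ge-y\}\tbinom{n_t(y)}{j-1}\Big]\le C_j\,(1+A_+/\Delta)\,e^{Qy+j(A+y)/10}.
\]
\item Fix $A$ and $y$, take $j=1$, and restrict the sum to $t\ge t_1$. Then it tends to $0$ if we let $\xi\downarrow\xi_c$ with $\Delta\to\infty$, and then $t_1\to\infty$.
\item Let $E$ be an event for the lateral part and the radial increments at positive times, and let $E_t$ be its shift by time $t$. Then for all $x\in\R$,
\[
\sum_te^{2t}\,\p\big[\cD_t^m,\ X_t\in[x,x+1],\ E_t\big]\le C_{A,m}\,(1+|x|)\,e^{-Qx}\,\E\big[\p[E\mid\text{\rm radial increments}]^{1/5}\big].
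\]
\end{enumerate}
\end{proposition}

Set $\mathsf p(y)=\p[R_0\ge y]^{1/5}$, so that $\mathsf p(y)\le Ce^{-3y_+}$. Let $\overline B$ and $\underline B$ be the maximum and minimum of $B$ on $[0,1]$. Define
\begin{align*}
\sT f(x)&=e^{\omega^2/2}\,\E_x\big[\mathsf p\big((-L-\overline B)\vee(\underline B-A)\big)f(B_1)\big],\\
\sT_yf(x)&=e^{\omega^2/2}\,\E_x\big[\mathsf p(-y-\overline B)f(B_1)\big],
\end{align*}
and $\sG=\sum_{n\ge0}\sT^n$. By time reversal, these operators have symmetric kernels. Put $\epsilon=1/20$ and
\[
v(x)=e^{-\epsilon(A-x)_+},\qquad F_0(x)=1+(A-x)_+/\Delta .
\]

\begin{lemma}\label{lem:green}
If $K_0$ is large enough, then $\sG v\le CF_0$.
\end{lemma}
\begin{proof}
\emph{Step 1. A test function.} Let $K$ be a large constant and $K_0=4K+100$. Put $a_-=-L-K$, $a_+=A+K$ and
\[
S(x)=\omega^{-1}\sin(\omega(x-a_-+4)).
\]
Then $S(a_-)\ge3$ and $s:=S(a_+)\in[\Delta/4,\Delta]$. Define
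\[
\widetilde F=S-\mathsf e,\qquad\mathsf e(x)=e^{-\epsilon(x-a_-)}+\tfrac s2\,e^{-\epsilon(a_+-x)} .
\]
Let $F$ equal $\widetilde F$ on $[a_-,a_+]$, and extend it by constants on both sides.

The function $\widetilde F-S/4$ is concave on $[a_-,a_+]$ and positive at the endpoints, so $S/4\le F\le S$ there. As $S$ is $1$-Lipschitz, we get $F(x+b)\le4F(x)(1+|b|)$ for all $x,b$, and $F\le CsF_0$. Also $F\ge csv$. Indeed, $S\ge s/2$ on the upper half of the interval, and $v\le1/s$ on the lower half. It suffices to prove
\begin{equation}\label{eq:lyap}
\sT F\le F-c\,s\,v,
\end{equation}
since iterating this gives $\sG v\le F/(cs)$.

\emph{Step 2. Starting points in $[a_-+K/2,a_+-K/2]$.} We have $e^{\omega^2/2}\E_xS(B_1)=S(x)$, so
\[
e^{\omega^2/2}\,\E_x\widetilde F(B_1)\le F(x)-\tfrac{\epsilon^2}2\,\mathsf e(x).
\]
The difference $F(x')-\widetilde F(x')$ is at most $2se^{x'-a_+}$ for $x'>a_+$, and at most $2e^{a_--x'}$ for $x'<a_-$. Its expectation at $x'=B_1$ is therefore at most $Cse^{-(a_+-x)^2/4}+Ce^{-(x-a_-)^2/4}$. If $K$ is large, this is at most $\epsilon^2\mathsf e(x)/8$. Since $\mathsf e\ge csv$, we obtain \eqref{eq:lyap}.

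\emph{Step 3. Other starting points.} Unless $B$ moves by more than $K/4$, the weight in $\sT$ is at most $\mathsf p(K/4)$. Using $F(B_1)\le4F(x)(1+|B_1-x|)$, we get $\sT F(x)\le F(x)/2$ for large $K$. This gives \eqref{eq:lyap} because $F\ge csv$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
We condition on the radial process, apply Lemma~\ref{lem:holder} to the variables $R_u$, and use \eqref{eq:girsanov}. A level at which both constraints of $\cD$ are imposed then contributes the operator $\sT$. A level at which we impose only $X_u^+\ge-y$ contributes $\sT_y$. Let $p_0$ be the density of $B_{t_0}$ under $\E_0$.

The sum in (i) is at most $C\langle p_0,(\sG\sT_y)^je^{-Q\,\cdot}\rangle$. From $\mathsf p(y)\le Ce^{-3y_+}$ we get, for $y\ge-A$,
\[
\sT_ye^{-Q\,\cdot}\le Ce^{Qy+\epsilon(A+y)}v,\qquad\sT_yF_0\le Ce^{2\epsilon(A+y)}v .
\]
Together with Lemma~\ref{lem:green}, this proves (i).

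The sum in (ii) is at most $C\langle p_0,\sT^nF_0\rangle$, where $n=\lfloor t_1-t_0\rfloor$. For fixed $n$, the part $(A-x)_+/\Delta$ of $F_0$ contributes $o(1)$. The constant part contributes at most
\[
Ce^{\omega^2n/2}\,\E_0\prod_{k<n}\min\big\{1,\,C\exp\big(-3(\min\nolimits_{[t_0+k,t_0+k+1]}B-A)\big)\big\}.
\]
The expectation does not depend on $\xi$. It tends to $0$ as $n\to\infty$, since $\limsup_{t\to\infty}B_t=\infty$.

For (iii), an exceptional level has $X_u^+\ge A$ and so contributes $\sT_{-A}$. The event $E_t$ is one more factor in Lemma~\ref{lem:holder}. By symmetry of the kernels, the resulting density of $B_t$, summed over $t$, is $\sum_{i\le m}(\sG\sT_{-A})^i\sG p_0$. Since $p_0\le C_Av$, this is at most $C_{A,m}F_0$.
\end{proof}

\begin{lemma}\label{lem:tail}
Let $\psi$ be either $\phi$ or a zero-boundary GFF on $B_{1/2}$. Then for all $x\in\R$,
\[
\p\Big[\sup_{z\in B_{1/10}}N_\psi^{1/10}(z)>e^{\xi(x-\pi/\omega)}\Big]\le C(1+|x|)e^{-Qx}.
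\]
\end{lemma}
\begin{proof}
We may assume that $x$ is large. In both cases we can couple $\psi$ with $h$ so that the functions $h-h_1(w)-\psi$ on $B_{1/5}$, for $w\in B_{1/5}$, are jointly continuous and independent of $\psi|_{B_{1/5}}$. Choose $K$ so that they are all bounded by $K$ with probability at least $1/2$. By independence, it suffices to work on this event.

Take $t_0=3$, $L=\pi/\omega-x+K$ and $A=x-K-K_0$, so that $\Delta=K_0$. Suppose that $z$ has $N_\psi^{1/10}(z)>e^{\xi(x-\pi/\omega)}$. Let $t$ be the first level at which $\sigma_t(z)$, computed with $\psi$, exceeds $e^{\xi(A-K)}$. By \eqref{eq:sandwich}, the point $w=[z]_t$ satisfies $\cD_t^0(w)$ and $X_t^+(w)-h_1(w)\ge A-2K$. There are $O(e^{2t})$ possible grid points. So Proposition~\ref{prop:count}(i), with $j=1$ and $y=2K-A$, bounds the probability by $C(1+A)e^{-QA}$.

If there is no such level, then at every level some grid point satisfies $\cD_t^0(w)$ and $X_t^+(w)-h_1(w)\ge-L$. This has probability zero, because the sum in Proposition~\ref{prop:count}(i) with $y=L$ is finite.
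\end{proof}

\section{Tightness: lower bound}\label{sec:lower}

We now show that Lemma~\ref{lem:tail} has the correct order.

\begin{proposition}\label{prop:lower}
There is $c>0$ such that $\sup_{\overline{B_{1/10}}}N_\phi^{1/10}\ge ce^{-\pi\xi/\omega}$ with probability at least $c$.
\end{proposition}

We confine the process to a strip which rises slowly. The rise makes the errors from the metric summable over all scales. Set
\[
q=Q+\omega^3,\qquad\ell=\pi/\omega+4\pi,\qquad\theta=\tfrac12(4-q^2-\pi^2/\ell^2).
\]
For small $\omega$ we have $q^2\le Q^2+5\omega^3$ and $\pi^2/\ell^2\le\omega^2-7\omega^3$, so $\theta\ge\omega^3$. Let $V_t(z)=\ell-1+\phi_t(z)-qt$, and consider the mean one martingale
\[
Z_t(z)=e^{q\phi_t(z)-q^2t/2+\pi^2t/(2\ell^2)}\,\frac{\sin(\pi V_t(z)/\ell)}{\sin(\pi/\ell)}\,\one\{V_s(z)\in(0,\ell)\text{ for all }s\le t\}.
\]
Let $\p^z$ have density $Z_t(z)$ on $\cF_t$. Under $\p^z$, the process $V=V(z)$ is a Brownian motion conditioned to stay in $(0,\ell)$. Put $d(y)=\min(y,\ell-y)$. The standard bounds for the Dirichlet heat kernel of an interval show that $V_t$ has density at most
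\begin{equation}\label{eq:taboo}
Cd(y)^2\big(t^{-3/2}e^{-(\ell-1-y)^2/(4t)}+\ell^{-3}\big).
\end{equation}

\begin{lemma}\label{lem:second}
We have $\sup_t\E\big[(\int_{B_{1/10}}Z_t(z)\,dz)^2\big]\le C$.
\end{lemma}
\begin{proof}
By \eqref{eq:taboo},
\[
\E Z_u(z)^2=\E^zZ_u(z)\le Ce^{(2-\theta)u}\,\E^z\big[(\ell-V_u)e^{-(\ell-V_u)}\big]\le Ce^{(2-\theta)u}\big((1+u)^{-3/2}+\omega^3\big).
\]
If $|z-w|\ge e^{-u}/10$, the two martingales evolve independently after time $u$. Hence $\E Z_t(z)Z_t(w)\le\E Z_u(z)^2$. The second moment is therefore at most
\[
C+C\int_0^\infty e^{-2u}\,\E Z_u(0)^2\,du\le C(1+\omega^3/\theta)\le C.\qedhere
\]
\end{proof}

For $k\ge0$, let $\mathfrak d_k(z)$ be the infimal $D_\phi$-length of a path in $\A_{e^{-k}/50,\,e^{-k}/5}(z)$ with diameter at least $e^{-k}/100$. Suppose that a path surrounds $z$, and that its maximal distance from $z$ lies in $[e^{-k-1}/10,e^{-k}/10)$. Then it has a subpath of this kind, starting from its farthest point, so its length is at least $\mathfrak d_k(z)$.

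\begin{lemma}\label{lem:bad}
There are events $\mathcal B_k(z)\supseteq\{\mathfrak d_k(z)<e^{-\xi(\ell+K)}\}$ such that, for all $K>0$ and $t\geq k+3$,
\[
\E[Z_t(z)\one_{\mathcal B_k(z)}]\le C\omega^3e^{-(K+\omega^3k)/4}.
\]
\end{lemma}
\begin{proof}
Put $n=k+3$. Let $O$ be the left side of \eqref{eq:osc}. Define $R$ so that $e^{-\xi(R+Qk)}$ is the quantity $\mathfrak d_k(z)$ computed with $\phi^{(n)}$. By Weyl scaling,
\[
\xi^{-1}\log\mathfrak d_k(z)\ge\phi_n(z)-Qk-O-R\ge V_n-\ell+\omega^3k-O-R .
\]
So we may take $\mathcal B_k(z)=\{O+R>V_n+\omega^3k+K\}$.

The range of $\phi^{(n)}$ is smaller than $e^{-k}/50$. Thus $R$ is independent of $\cF_n$ and $\phi_\cdot(z)$ jointly. Also $\E e^{R/4}\le C$ by Lemma~\ref{lem:long}. By Markov's inequality, it remains to show that $\E^ze^{(O-V_n)/4}\le C\omega^3$.

By \eqref{eq:osc} and convexity, $e^{O/4}\le C\sum_{j\le n}e^{(j-n)/2}e^{C\Gamma_j}$. Next,
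\[
\frac{\sin(\pi V_n/\ell)}{\sin(\pi V_{j-1}/\ell)}\le1+\frac{C|V_n-V_{j-1}|}{d(V_{j-1})}.
\]
Under the exponential tilt alone, $V$ is a Brownian motion and $\Gamma_j$ has Gaussian tails. So the Cauchy--Schwarz inequality gives
\[
\E^z\big[e^{C\Gamma_j-V_n/4}\,\big|\,\cF_{j-1}\big]\le Ce^{(n-j)/4}\big(1+1/d(V_{j-1})\big)e^{-V_{j-1}/4}.
\]
By \eqref{eq:taboo}, the $\p^z$-expectation of the right side is at most $Ce^{(n-j)/4}\omega^3$. Summing over $j$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Choose $K$ so that the bounds in Lemma~\ref{lem:bad} sum over $k$ to at most $1/2$. This is possible uniformly in $\xi$. Integrate $Z_t(z)$ over those $z\in B_{1/10}$ for which none of the events $\mathcal B_k(z)$, $k\le t-3$, occurs. The result has mean at least $c$, and bounded second moment by Lemma~\ref{lem:second}. So with probability at least $c$ there is such a point $z_t$.

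By Fatou's lemma, with probability at least $c$ this holds for infinitely many integers $t$. Let $z$ be a limit point of the $z_t$. A path in $B_{1/10}(z)$ which surrounds $z$ also surrounds $z_t$, and lies in $B_{1/10}(z_t)$, for arbitrarily large $t$. Its length is therefore at least $e^{-\xi(\ell+K)}$.
\end{proof}

\section{Identifying the limit: the ends}\label{sec:poisson}

In this section we prove Theorem~\ref{thm:poisson}. For rational $t\ge0$, set
\[
W_\xi^{(t)}=e^{\pi/\omega}\big(N_{\phi^{(t)}}^{\,e^{-t}/10}\big)^{1/\xi},\qquad W_\xi^h=e^{\pi/\omega}(N^\xi)^{1/\xi}.
\]
The space of upper semicontinuous functions with values in $[0,\infty]$ is compact. So along a subsequence of any sequence $\xi_n\downarrow\xi_c$, these functions converge in law, jointly with the white noise, to limits $W^{(t)}$ and $W^h$. Write $W=W^{(0)}$.

\begin{proposition}\label{prop:cox}
There is $\kappa\in(0,\infty)$ such that, given $\cF_\infty$, the points $(z,\log W(z))$ with $W(z)>0$ form a Poisson process with intensity $\kappa\,\mu'(dz)\otimes2e^{-2x}dx$.
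\end{proposition}

We first list the properties which pass to the limit.
\begin{enumerate}[(P1)]
\item The pair $(W^{(t)},(\phi_{t+s}-\phi_t)_{s\ge0})$ is independent of $\cF_t$, is stationary, and has range of dependence at most $e^{-t}/2$.
\item After rescaling space by $e^t$ and multiplying $W^{(t)}$ by $e^{2t}$, this pair has the law of $(W,(\phi_s)_{s\geq0})$.
\item We have $\p[\sup_{B_{1/10}}W>e^x]\le C(1+|x|)e^{-2x}$, and $W\not\equiv0$ with positive probability.
\item We have $W=e^{\phi_t}W^{(t)}$ and $W^h=e^gW$.
\end{enumerate}
Properties (P1) and (P2) follow from locality, scaling and $Q\to2$. Property (P3) follows from Lemma~\ref{lem:tail} and Proposition~\ref{prop:lower}.

For (P4), Lemma~\ref{lem:tail} shows that all the girths involved tend to $0$ locally uniformly in probability. By Lemma~\ref{lem:long} and \eqref{eq:macro}, they are then determined by paths whose diameter tends to $0$. On such paths $\phi_t$ and $g$ are nearly constant, and (P4) follows from Weyl scaling.

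For $\beta>0$ and $x\in\R$, let $\Lambda(\beta,x)$ be the expected number per unit area of points $z$ such that
\begin{equation}\label{eq:trunc}
W(z)>e^x\qquad\text{and}\qquad\sup_{s\ge0}Y_s(z)\le\beta .
\end{equation}

\begin{lemma}\label{lem:finite}
We have $\Lambda(\beta,x)<\infty$.
\end{lemma}
\begin{proof}
Take $t\in\N$ and a square of side $e^{-t}/10$ with center $w$. Let $\Xi$ be the left side of \eqref{eq:osc} at $w$ with $n=t$. By (P1)--(P4), the conditional probability given $\cF_t$ that the square contains a point satisfying \eqref{eq:trunc} is at most
\[
C\,\one\{\textstyle\sup_{s\le t}Y_s(w)\le\beta+\Xi\}\,(1+|x|+|Y_t(w)|+\Xi)\,e^{2(Y_t(w)+\Xi-x)}.
\]
Let $\E^*$ denote expectation after tilting by $e^{2Y_t(w)+2t}$. Under the tilt, $Y=Y(w)$ is a standard Brownian motion. The expected number of occupied squares per unit area is at most
\[
C_{\beta,x}\sum_{n\ge1}e^{3n}\,\E^*\big[M_t^n\,\one\{\Xi\ge n-1\}\big],\qquad M^n_t:=(\beta+n+1-Y_t)\,\one\{\textstyle\sup_{s\le t}Y_s\le\beta+n\}.
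\]
Each $M^n$ is a supermartingale, and $M^n\geq1$ whenever it is non-zero. Hence
\[
\E^*[M^n_j\one\{\Gamma_j\ge u\}\mid\cF_{j-1}]\le CM^n_{j-1}e^{-cu^2}.
\]
If $n\ge2$ and $\Xi\ge n-1$, then by \eqref{eq:osc} some $j\le t$ has $\Gamma_j\ge cne^{(t-j)/2}$. Summing over $j$ and $n$ gives a bound which does not depend on $t$. Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cox}]
\emph{Step 1. The conditional intensity.} Let $\mathsf n(U)$ be the number of points of a bounded set $U$ which satisfy \eqref{eq:trunc}. By (P1), (P2), (P4) and Campbell's formula,
\begin{equation}\label{eq:campbell}
\E[\mathsf n(U)\mid\cF_t]=\int_Ue^{2t}\,\Lambda(\beta-Y_t(z),\,x-Y_t(z))\,\one\{\textstyle\sup_{s\le t}Y_s(z)\le\beta\}\,dz .
\end{equation}
Fix $a\in\R$ and put $f(\beta)=e^{2(\beta+a)}\Lambda(\beta,\beta+a)$. Take expectations in \eqref{eq:campbell} and apply Girsanov's theorem. This gives
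\[
f(\beta)=\E_\beta\big[f(B_t)\,\one\{\min\nolimits_{[0,t]}B>0\}\big]\quad\text{for all rational }t>0.
\]
The right side is a smooth solution of the heat equation which does not depend on $t$, so $f$ is affine. Constants are not invariant under killing, so $f$ is linear. Thus $\Lambda(\beta,x)=\kappa(x-\beta)\,\beta e^{-2x}$ for some finite function $\kappa$, and \eqref{eq:campbell} becomes
\begin{equation}\label{eq:campbell2}
\E[\mathsf n(U)\mid\cF_t]=\kappa(x-\beta)\,e^{-2x}\,\mu_t^\beta(U).
\end{equation}

\emph{Step 2. Poisson approximation.} Let $U$ be a rectangle. Cut it along the grid $e^{-t}\Z^2$. For each cell $S$, let $I_S=\one\{\mathsf n(S)\ge1\}$ and $p_S=\E[I_S\mid\cF_t]$. Given $\cF_t$, each $I_S$ is independent of the cells not adjacent to $S$. The Chen--Stein bound \cite{AGG} gives
\[
\Big|\p[\mathsf n(U)=0\mid\cF_t]-e^{-\sum_Sp_S}\Big|\le C\max_Sp_S\sum_Sp_S+C\sum_{S\ne S'\text{ adjacent}}\E[I_SI_{S'}\mid\cF_t].
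\]
The points counted by $\mathsf n(U)$ form a finite set which does not depend on $t$, and $\E\,\mathsf n(U)<\infty$. By dominated convergence, the last sum tends to $0$ in $L^1$, and so does $\E[\mathsf n(U)\mid\cF_t]-\sum_Sp_S$.

Now work on the $\cF_\infty$-measurable event that $Y_s<\beta$ on a neighborhood of $U$ for all $s$. There $\max_Sp_S\to0$, by \eqref{eq:campbell2} and because $\mu'$ has no atoms. Martingale convergence gives, on this event,
\[
\p[W\le e^x\text{ on }U\mid\cF_\infty]=\exp\big(-\kappa(x-\beta)\,e^{-2x}\mu'(U)\big).
\]

\emph{Step 3. Conclusion.} The left side does not depend on $\beta$. The events above increase with $\beta$, and their union has probability $1$. Since $x$ is arbitrary, $\kappa$ is constant. It is positive by (P3). Step 2 applies without change to finitely many disjoint rectangles with different thresholds $x$. The resulting probabilities determine the law of $W$.
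\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poisson}]
By Proposition~\ref{prop:cox} and (P4), given $h$, the set $\{W^h>y\}$ is Poisson with intensity $\kappa'y^{-2}\mu$. The constant $\kappa'\in(0,\infty)$ may depend on the subsequence.

Define $\m(\xi)$ to be the quantile of $\sup_{B_1}N^\xi$ of order $\E e^{-\mu(B_1)}$. Along the subsequence, $e^{\pi\xi/\omega}\m(\xi)\to(\kappa')^{\xi_c/2}$. So the limit of $N^\xi/\m(\xi)$ exceeds $x$ on a Poisson set of intensity $x^{-2/\xi_c}\mu=x^{-d_2}\mu$. This law does not depend on the subsequence. Since every sequence has such a subsequence, we obtain both the convergence and the bounds on $\m(\xi)$.
\end{proof}

The law of $h$ does not depend on $\xi$, so the convergence is stable. It therefore persists if we add a constant to $h$ or make an absolutely continuous change of its law.

\section{Identifying the limit: the baby universes}\label{sec:sphere}

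In this section we prove Theorem~\ref{thm:sphere}. Put $\delta=\lambda^{-1/d_2}\m(\xi)$. Let $\overline{B_r(o)}$ be the smallest closed disk containing $\cE$, and let $\tau=\log(1/r)\in(0,\infty]$. We zoom in by the map
\[
\Theta_{w,t}(\psi,S)=(\psi(w+e^{-t}\cdot)-Qt,\ e^t(S-w)).
\]

\subsection{The limiting measure}
We define an infinite measure $\LL$ on pairs $(\psi,\Pi)$. The lateral part of $\psi$ around $0$ is that of a GFF. It is independent of the process $X_t=\psi_{e^{-t}}(0)-2t$, $t\in\R$, which is constructed as follows.
\begin{itemize}
\item Choose $(x,b)$ according to $e^{-2x}\one_{x<b}\,dx\,db$, and set $X_0=x$.
\item For positive times, $X$ is a Brownian motion with drift $-2$.
\item Backwards from time $0$, it is a Brownian motion until it hits $b$. After that it is $b$ minus a three-dimensional Bessel process started from $0$.
\end{itemize}
Given $\psi$, the set $\Pi$ is Poisson with intensity $\lambda\mu_\psi$. By the Bessel decay and the fractional moments of $\mu$, we have $\mu_\psi(\C)<\infty$ a.e.

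By Williams' decomposition \cite{Wil}, on $\{b\le\beta\}$ the variable $X_0$ has density $(\beta-x)e^{-2x}$, and $(\beta-X_{-t})_{t\ge0}$ is a three-dimensional Bessel process. Equivalently, for any $n>0$, the restriction of $X$ to $[-n,0]$ is described on this event as follows:
\begin{equation}\label{eq:L}
\parbox{0.82\textwidth}{$X_{-n}$ has density $\beta-y$ on $(-\infty,\beta)$, and $X$ then evolves as a Brownian motion killed at $\beta$ and weighted by $e^{-2X_0}$.}
\end{equation}
Letting $\beta\to\infty$, we see that a shift of time multiplies $\LL$ by a constant.

\begin{lemma}\label{lem:Lfinite}
Let $E$ be determined by $(\psi,\Pi)$ in $\overline{B_1}$, and suppose that $\p[E\mid X_0=x]\le Ce^{3x}$. Then $\LL[E,\ \Pi\subset\overline{B_1}]<\infty$.
\end{lemma}
\begin{proof}
Consider the annulus which corresponds to the first unit of backward time after $X$ hits $b$. Its mass is $e^{2b}\Upsilon$, where $\Upsilon$ is independent of $(x,b)$ and $\E\Upsilon^{-1}<\infty$. So, given $(x,b)$, it contains no point of $\Pi$ with probability at most $Ce^{-2b}$. By H\"older's inequality, the measure in question is at most
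\[
C\int e^{-2x}\min(1,e^{9x/4})\int_x^\infty\min(1,e^{-b/2})\,db\,dx<\infty.\qedhere
\]
\end{proof}

We will use the following two-point bound. Suppose that the radial process has height $x$ at the unit circle, and take two disjoint balls in $B_1$. Given the field outside these balls, Lemma~\ref{lem:tail} and the Markov property show that
\begin{equation}\label{eq:two}
\p[\text{the concentric balls of $1/5$ the radius both contain a point of girth}\ge\delta]\le Ce^{3(x+\Xi)}.
\end{equation}
Here $\Xi$ has Gaussian tails, and $x+\Xi$ bounds the harmonic extension on the concentric balls of $2/5$ the radius. After averaging, the bound passes to the limit and holds for $\Pi$.

Call $G\ge0$ a \emph{test function} if it is a bounded continuous function of $(\psi,S)$ which depends on $\psi$ only in a bounded region, multiplied by the indicator of the following event: the smallest disk containing $S$ has radius in $(e^{-1},1]$ and center in a fixed ball $B_\rho$. By \eqref{eq:two}, Lemma~\ref{lem:Lfinite} and a time shift, $\LL[G]<\infty$. Define
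\[
I(G)=\E\Big[\one_{\cA_M\cap\{r>0\}}\,e^{2\lfloor\tau\rfloor}\int_\C G\big(\Theta_{w,\lfloor\tau\rfloor}(h,\cE)\big)\,dw\Big].
\]

We take $M$ to be an integer, which suffices by monotonicity of $\cA_M$ and Theorem~\ref{thm:poisson}. We will introduce a third integer parameter $T$, which tends to $\infty$ after $M$. To prove the iterated limit, it is enough to work along sequences $(\xi,M,T)$ in which each parameter converges as much more slowly than the previous one as we please, and we may pass to subsequences. All limits below are taken along such a sequence.

\begin{proposition}\label{prop:entrance}
We have $\p[\cA_M,\,r=0]\to0$. There is $\kappa_*\in(0,\infty)$ such that $I(G)\to\kappa_*\LL[G]$ for all test functions $G$.
\end{proposition}

\subsection{Leaving a neck}
Fix $K\in\N$ and let $\Omega_K=\{\sup_{B_1}|h_1|\le K\}$. Take $t_0=3$ and $L=K-\xi^{-1}\log\delta$. By Theorem~\ref{thm:poisson}, $L=\pi/\omega+O(1)$, so \eqref{eq:slack} holds for some $A$ which does not depend on $\xi$. From now on we include the condition $|h_1(w)|\le K$ in $\cD_t^m(w)$. Proposition~\ref{prop:count}(iii) then holds for $X(w)$, even with a supremum over $w$ inside the sum.

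Say that a level $k$ is \emph{high} for $z$ if $h_{e^{-k-1/2}}([z]_k)-Q(k+\frac12)>A-K$. By \eqref{eq:sandwich}, on $\Omega_K\cap\{\cE\neq\emptyset\}$ we have:
\begin{equation}\label{eq:impliesD}
\parbox{0.82\textwidth}{If $k\le\tau$, if $|w-o|\le e^{-k}/1000$, and if at most $m$ levels less than $k$ are high for $o$, then $\cD_k^m(w)$ occurs.}
\end{equation}

For an integer $t\ge M$ put $t'=t-T$. For $|w|<1/2-e^{1-t'}$, let $\mathcal O^j=\mathcal O^j(w,t)$ be the event that the following all hold.
\begin{itemize}
\item We have $|h_1(w)|\le K$, and exactly $j$ levels less than $t'$ are high for $w$.
\item No path of length less than $\delta$ outside $\overline{B_{e^{-t'}}(w)}$ surrounds $w$.
\item Each point of $\overline{B_{1/2}}\setminus B_{e^{1-t'}}(w)$ is surrounded by such a path.
\end{itemize}
For other $w$, let $\mathcal O^j$ be empty. This event is determined by the field outside $B_{e^{-t'}}(w)$. It implies $\cD^j_u(w)$ for $u\le t'$.

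Let $\cE'$ be the set of points of $B_{e^{1-t'}}(w)$ which are not surrounded by a path of length less than $\delta$ in $B_{e^{2-t'}}(w)$. Let $\mathcal Z$ be the event that all paths in $B_{e^{2-t'}}(w)$ of diameter at least $e^{-t'}$ have length at least $\delta$. On $\mathcal Z$, a path of length less than $\delta$ which meets $\overline{B_{e^{1-t'}}(w)}$ has diameter less than $2e^{-t'}$, and stays within $e^{-t'}$ of each of its points in that ball. Hence, on $\mathcal Z\cap\Omega_K$ and for admissible $w$,
\begin{equation}\label{eq:factor}
\emptyset\ne\cE\subset B_{e^{1-t'}}(w)\iff\cE'\ne\emptyset\text{ and some }\mathcal O^j\text{ occurs},
\end{equation}
and in that case $\cE=\cE'$. The implication from right to left does not need $\Omega_K$.

For $\beta>0$, let $\mathcal V=\{\max_{[t',t]}X(w)\le\beta,\ X_t(w)\ge-\beta\}$. For a quantity $f$ depending on $(w,t)$, write
\[
\operatorname{mass}(f)=\sum_{t\ge M}e^{2t}\int_{B_1}\E[f]\,dw .
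\]

\begin{lemma}\label{lem:errors}
Fix $K,m,\beta$, and let $\mathcal W=\cD^m_{t'-3}(w)\cap\mathcal V$.
\begin{enumerate}[(i)]
\item We have $\sum_te^{2t}\sup_w\p[\mathcal W]\le C$, and $\operatorname{mass}(\mathcal W\setminus\mathcal Z)\to0$.
\item The part of $\mathcal W$ on which $\cE'\not\subset B_{e^{n-t}}(w)$, or $X_k^+(w)>A-K$ for some $k\in[t',t-n]$, has mass at most $Cn^{-1/2}$ in the limit.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:count}(iii) at time $t'-3$, and then \eqref{eq:girsanov} up to time $t$. For fixed $T$ we have $e^{\omega^2T}\to1$. So masses are bounded by integrals for a Brownian motion started from the measure $C(1+|x|)\,dx$, killed at $\beta$ from time $t'$ on, and required to end in $[-\beta,\beta]$.

The function $\beta-x$ is invariant for killed Brownian motion. Hence the density at every time in $[t',t]$ is at most $C(1+\beta-x)$. This gives the first bound in (i). The second follows from Lemma~\ref{lem:long} and dominated convergence, since $\delta\to0$ for fixed $T$.

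For (ii), consider the event that $X_k^+(w)>A-K$, or that $\cE'$ meets $\overline{\A_{e^{-k-1},e^{-k}}(w)}$. By Proposition~\ref{prop:R} and Lemma~\ref{lem:tail}, its conditional probability given the radial process is at most $C\exp(\max_{|u-k|\le2}X_u(w))$. The killed transition density from $x$ to $y$ in time $u$ is at most $C(\beta-x)(\beta-y)u^{-3/2}$. So this event has mass at most $C(t-k)^{-3/2}$, and we sum over $k\le t-n$.
\end{proof}

\begin{lemma}\label{lem:forget}
After passing to a subsequence, there are constants $\kappa_j=\kappa_j(K)\in[0,\infty)$, which do not depend on $\beta$, with the following property. Let $G$ be bounded, depend on $\psi$ only in a bounded region, vanish unless $S$ lies in a fixed ball, and be $\LL$-a.e.\ continuous in $S$. Then
\[
\operatorname{mass}\big(\one_{\mathcal O^j\cap\mathcal V}\,G(\Theta_{w,t}(h,\cE'))\big)\longrightarrow\kappa_j\,\LL[G;\ b\le\beta,\ X_0\ge-\beta].
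\]
\end{lemma}
\begin{proof}
\emph{Step 1. Localization.} By Lemma~\ref{lem:errors}(ii), we may replace $\cE'$ by $\cE'\cap B_{e^{n-1-t}}(w)$ at a cost of $O(n^{-1/2})$. As in Lemma~\ref{lem:errors}(i), we may define this set using only paths in $B_{e^{n-t}}(w)$. For large $n$, the function $G$ then depends only on the field in $B_{e^{n-t}}(w)$.

Let $\gamma_j$ be the measure which records $X_{t'}(w)$ and the lateral part at time $t'$, with weight $\sum_te^{2t'}\int\E[\one_{\mathcal O^j}e^{QX_{t'}(w)}\,\cdot\,]\,dw$. Proposition~\ref{prop:count}(iii) gives
\begin{equation}\label{eq:gamma}
\gamma_j([x,x+1]\times E)\le C(1+|x|)\,\p[E]^{1/5}.
\end{equation}
By the Markov property and \eqref{eq:girsanov}, our mass is a $\gamma_j$-integral. In it, the radial process runs for time $T$ as a Brownian motion killed at $\beta$, with weight $e^{\omega^2T/2}e^{-QB_T}$.

\emph{Step 2. The lateral part.} Fix the radial path. The conditional expectation of $G$ given the lateral part at time $t'$ differs from its mean by $O(e^{n-T})$ in $L^2$. By \eqref{eq:gamma}, we may therefore replace the lateral part after time $t-n$ by an independent stationary copy.

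\emph{Step 3. The radial part.} By \eqref{eq:gamma}, starting points $x\notin[-T^{2/3},-T^{1/3}]$ contribute $o(1)$. For $x$ in this interval, the reflection principle shows that the killed density at $y$, at time $T-n$, is
\[
(1+o(1))\,a_T(x)\,(\beta-y),\qquad a_T(x):=2|x|\,(2\pi T^3)^{-1/2}e^{-x^2/(2T)},
\]
uniformly for bounded $y$. Large $|y|$ contribute little, since $X_t\ge-\beta$. The integral of $a_T$ over this interval with respect to $\gamma_j$ is bounded, by \eqref{eq:gamma}. Let $\kappa_j$ be its limit along a subsequence.

Comparing with \eqref{eq:L}, we see that the resulting measure for the zoomed field in $B_{e^n}$ converges in total variation to $\kappa_j$ times the required restriction of $\LL$. This restriction is absolutely continuous with respect to a GFF plus a constant. By the stable form of Theorem~\ref{thm:poisson}, the zoomed set converges, jointly with the field, to $\Pi\cap B_{e^{n-1}}$. Finally we let $n\to\infty$.
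\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:entrance}]
Let $J$ be the number of levels $k<\tau$ which are high for $o$. Let $I_m(G)$ be defined as $I(G)$, but restricted to $\Omega_K\cap\{J\le m\}$.

\emph{Step 1. Clusters with few high levels.} We claim that for every test function $G$,
\begin{equation}\label{eq:squeeze}
\limsup I_m(G)\le\Big(\sum_{j\le m}\kappa_j\Big)\LL[G]\le\liminf I(G).
\end{equation}
The second inequality follows from \eqref{eq:factor} and Lemmas~\ref{lem:errors}(i) and~\ref{lem:forget}, by letting $\beta\to\infty$.

For the first, put $t=\lfloor\tau\rfloor$ and consider $w$ with $|w-o|\le\rho e^{-t}$. We start by showing that $\mathcal V$ holds outside an event whose probability tends to $0$ as $\beta\to\infty$. Let $k_0$ be a large constant depending on $\rho$.

Suppose that $X_u(w)>\beta$ for some $u\in[k,k+1]$ with $t'\le k<t$. By \eqref{eq:impliesD}, the event $\cD^m_{k-k_0}([o]_k)$ occurs. If the height around $[o]_k$ at time $k-k_0$ is $x$, then some nearby circle average has increased by $\beta-x-O(1)$. By Proposition~\ref{prop:count}(iii) and a union bound over $k$ and $\mathcal L_k$, the probability is at most
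\[
C\int(1+|x|)\,e^{-Qx}\,e^{-c(\beta-x)_+^2}\,dx=O(e^{-\beta}).
\]

Suppose next that $X_t(w)<-\beta$. The set $\cE$ has two points at distance at least $e^{-t-1}$, and they lie in one of boundedly many pairs of balls as in \eqref{eq:two}. We apply \eqref{eq:two}, and then Proposition~\ref{prop:count}(iii) around $[o]_t$ at time $t-k_0$. Heights $x<-\beta/2$ at that time contribute at most $C\int_{-\infty}^{-\beta/2}(1+|x|)e^{(3-Q)x}dx$. Heights $x\ge-\beta/2$ require a Gaussian deviation of order $\beta$, and contribute $O(e^{-c\beta^2})$. This proves the assertion about $\mathcal V$.

By \eqref{eq:impliesD} and Lemma~\ref{lem:errors}(i), we may also assume $\mathcal Z$. We have $[w]_k=[o]_k$ for all $k<t'$, unless $w$ lies in a deterministic set of area $O(e^{-T})$. This set is negligible by Lemma~\ref{lem:errors}(i). By Theorem~\ref{thm:poisson}, we may assume that $\cE$ is not within distance $e^{2+T-M}$ of $\partial B_{1/2}$. Now \eqref{eq:factor} shows that $\mathcal O^j$ occurs for some $j\le m$, and that $\cE=\cE'$. Lemma~\ref{lem:forget} gives \eqref{eq:squeeze}.

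Since $I(G)$ is bounded, \eqref{eq:squeeze} also shows that $\sum_j\kappa_j<\infty$.

\emph{Step 2. Clusters with many high levels.} We claim that
\begin{equation}\label{eq:J}
\lim_{m\to\infty}\limsup\p[\cA_M\cap\Omega_K\cap\{J>m\}]=0 .
\end{equation}
Let $t<\tau$ be the $(m+1)$th high level for $o$. By \eqref{eq:max}, the probability that $t<M$ is small for large $m$, since $(2-Q)M\to0$. So we may assume that $t\ge M$. Choose $w$ uniformly from $B_{e^{-t}/1000}(o)$.

The argument of Step 1 shows that we may assume $\mathcal V$, $\mathcal Z$, and $\mathcal O^j$ for some $j\le m$. The only change is that the lower bound on $X_t(w)$ now comes from the fact that $t$ is high, and Gaussian tails, in place of \eqref{eq:two}. By Lemma~\ref{lem:errors}(ii), we may also assume that no level in $[t',t-n]$ is high for $o$.

Let $H_i$ be the event that $\Pi\subset\overline{B_2}$, and that
\[
\sup_{|z|\le e^{-k}/100}\psi_{e^{-k-1/2}}(z)-2(k+\tfrac12)>A-K-1
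\]
for $k=0$ and for at least $i$ integers $k\le0$ in all. Lemma~\ref{lem:forget} bounds the remaining probability by $C\sum_{j\le m}\kappa_j\LL[H_{m+1-j}]$.

By Lemma~\ref{lem:Lfinite} and a time shift, $\LL[H_1]<\infty$. Since $X_{-k}\to-\infty$ at a polynomial rate, only finitely many $k\le0$ satisfy the inequality above, a.e. So $\LL[H_i]\to0$. As $\sum_j\kappa_j<\infty$, this proves \eqref{eq:J}.

\emph{Step 3. Conclusion.} On $\Omega_K\cap\{r=0\}$ we have $J=\infty$ a.s. Otherwise there is $m$ such that, for all large $k$, the point $w=[o]_k$ satisfies $\cD^m_k(w)$ and $X_k^+(w)\ge-L-K$. But by Proposition~\ref{prop:count}(iii), the expected number of such grid points is summable in $k$.

Now let $m\to\infty$ and then $K\to\infty$ in \eqref{eq:squeeze} and \eqref{eq:J}. We get $\p[\cA_M,\,r=0]\to0$ and $I(G)\to\kappa_*\LL[G]$, where $\kappa_*=\lim_K\sum_j\kappa_j(K)$. The constant is positive because $\p[\cA_M]$ has a positive limit.
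\end{proof}

\subsection{The limit is a critical quantum sphere}
\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Let $\mathcal R$ be the event that the smallest disk containing $\Pi$ has radius in $(e^{-1},1]$, and let $o$ be the center of this disk. Let $F$ be a bounded continuous function of the normalization of $(\psi,\Pi)$, depending on the field only in a bounded region. By Proposition~\ref{prop:entrance}, the conditional expectation of $F$ given $\cA_M$ converges to a constant multiple of $\LL[F;\,\mathcal R,\,o\in B_1]$. It remains to compute this.

\emph{Step 1. Translation invariance.} The functional $I$ is invariant under translations of $G$. Hence so is the restriction of $\LL$ to $\mathcal R$. The conditional probability of $\mathcal R$ given $\psi$ is positive and translation invariant. So the law of $\psi$ under $\LL$ is translation invariant. By Fubini's theorem, we may therefore replace $o$ by a sample from $\mu_\psi$:
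\[
\LL[F;\,\mathcal R,\,o\in B_1]=\LL\big[\mu_\psi(B_1)\,\Phi(\psi)\big],\qquad\Phi(\psi):=\frac{\E[F\one_{\mathcal R}\mid\psi]}{\mu_\psi(\C)} .
\]

\emph{Step 2. Rooting.} Restrict $\mu_\psi$ to the points whose radial process stays below $\beta$ at all times. This restriction is the limit of the truncated derivative martingale. By translation invariance, the field seen from one of its points is obtained, up to a constant, by weighting $\LL$ with
\[
(\beta-X_u)\,e^{2X_u+2u}\,\one\{\textstyle\sup_{s\le u}X_s\le\beta\}
\]
and letting $u\to\infty$. The lateral part is unchanged. By \eqref{eq:L}, the process $\beta-X$ becomes the stationary three-dimensional Bessel process, with invariant measure $y^2dy$.

Decompose this process at its minimum \cite{Wil}, and let $\beta\to\infty$. We find that $\LL[\mu_\psi(B_1)\Phi]$ is a constant multiple of the integral of $\Phi$ over the fields with
\[
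X_t=b-|\mathbf W_{t-\vartheta}|,
\]
where $(b,\vartheta)$ is distributed according to Lebesgue measure on $\R^2$.

\emph{Step 3. Integration.} Changing $\vartheta$ dilates the plane, which does not affect $F$. So integrating over $\vartheta$ replaces $\one_{\mathcal R}$ by $\one\{|\Pi|\ge2\}$. The area $a=\mu_\psi(\C)$ is proportional to $e^{2b}$. Hence $db$ becomes a multiple of $da/a$, independently of the unit area sphere $\psi-\frac12\log a$. Together with the factor $1/a$ in $\Phi$, the weight of area $a$ and $k$ points is
\[
\frac{da}{a^2}\,e^{-\lambda a}\frac{(\lambda a)^k}{k!}=\frac{\lambda}{k(k-1)}\cdot\frac{\lambda^{k-1}a^{k-2}e^{-\lambda a}}{(k-2)!}\,da,\qquad k\ge2 .
\]
Given $\psi$ and $k$, the points are independent samples from $\mu_\psi/a$. Since $\sum_{k\ge2}\frac1{k(k-1)}=1$, this is $\lambda$ times the law in the statement.
\end{proof}

\section{The threshold for uniform convergence}\label{sec:threshold}

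In this section we prove Theorem~\ref{thm:threshold}. As in \cite{DG3}, the main point is that no radial process spends too long near a given height. We consider the levels $t\in\{3,\frac72,4,\dots\}$, and let $\mathfrak t(z)$ be the first level with $\sigma_t(z)\le\delta/2$.

\begin{proposition}\label{prop:sum}
Suppose that $\xi\downarrow\xi_c$, $\delta\to0$ and $\delta/\m(\xi)\to\infty$. Fix $\rho,\eta>0$. For every large enough $t_1$, the following holds with limiting probability at least $1-\eta$. For all $z\in B_\rho$,
\[
t_1<\mathfrak t(z)<\infty\qquad\text{and}\qquad\sum_{t_1\le t\le\mathfrak t(z)}\sigma_t(z)\le\eta .
\]
\end{proposition}
\begin{proof}
Choose $K$ so that $|h_1|\le K$ on $B_{\rho+1}$ with probability at least $1-\eta/5$, and work on this event. Set $L=\max\{K-\xi^{-1}\log(\delta/2),\,3\pi/(4\omega)\}$. For fixed $A\geq0$, condition \eqref{eq:slack} holds eventually, and $\Delta\to\infty$. We apply Proposition~\ref{prop:count} for both values of $t_0$.

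First we argue as in Lemma~\ref{lem:tail}. If $A$ is large, then outside an event of probability $\eta/5$, every $z\in B_\rho$ has $\mathfrak t(z)<\infty$ and $\sigma_t(z)\le e^{\xi(A-K)}$ for all $t<\mathfrak t(z)$. In that case $\cD_t^0([z]_t)$ occurs for all $t<\mathfrak t(z)$.

Next, call a level $t<\mathfrak t(z)$ \emph{$y$-heavy} if $\sigma_t(z)\ge e^{\xi(K-y)}$. Let $n_y=\lceil e^{y/5}\rceil$. Suppose that $z$ has more than $2n_y$ levels which are $y$-heavy. Then for one value of $t_0$, some grid point contributes at least $\binom{n_y}{31}$ to the sum in Proposition~\ref{prop:count}(i) with $j=32$. For large $y$, the probability that such a $z$ exists is at most
\[
C_A\,e^{2y+32y/10-31y/5}=C_Ae^{-y}.
\]
So if $y_0$ is large, then outside an event of probability $\eta/5$ this happens for no integer $y\ge y_0$.

By Proposition~\ref{prop:count}(ii), if $t_1$ is large then outside an event of limiting probability $\eta/5$, no level $t\ge t_1$ is $y_0$-heavy for any $z\in B_\rho$. On the remaining event, the sum in the statement is at most
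\[
\delta+\sum_{y>y_0}2n_y\,e^{\xi(K-y+1)}.
\]
Since $\xi>2/5$, this is at most $\eta$ if $y_0$ was chosen large enough. Finally, $\mathfrak t>t_1$ on $B_\rho$ with probability tending to $1$, by Lemma~\ref{lem:long}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Suppose first that $\delta_n/\m(\xi_n)$ is bounded along a subsequence. By Theorem~\ref{thm:poisson}, along that subsequence there is $z\in B_1$ with $N(z)>\delta_n$ with probability bounded away from $0$. For such $z$ we have $D^{\xi_n,\delta_n}(z,\cdot)=\infty$, so the convergence fails.

Suppose now that $\delta_n/\m(\xi_n)\to\infty$. By Lemma~\ref{lem:conv}, we may pass to a subsequence along which $D^{\xi_n}\to D^{\xi_c}$ a.s. Fix $\rho,\eta>0$.

\emph{Lower bound.} By \eqref{eq:macro}, the paths of length at most $\delta_n$ which surround points of $B_\rho$ have diameters tending uniformly to $0$ in probability. The function $D^{\xi_c}$ is continuous. So the lower semicontinuous convergence and compactness give $D^{\xi_n,\delta_n}\ge D^{\xi_c}-\eta$ on $B_\rho\times B_\rho$, with probability tending to $1$.

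\emph{Upper bound.} Take $t_1$ large enough for Proposition~\ref{prop:sum} on $B_{\rho+1}$. Take it also so large that, with probability at least $1-\eta$, points of $B_{\rho+2}$ within Euclidean distance $10e^{-t_1}$ have $D^{\xi_c}$-distance at most $\eta$.

For each $z\in B_{\rho+1}$, join near-minimal circuits and crossings from level $t_1$ to level $\mathfrak t(z)$. This gives a connected set of $D^{\xi_n}$-diameter at most $2\eta$. It contains a circuit $P_z$ at level $t_1$, and a path of length at most $\delta_n$ which surrounds $z$. Therefore
\[
D^{\xi_n,\delta_n}(z,w)\le D^{\xi_n}(P_z,P_w)+4\eta .
\]

Fix a finite $e^{-t_1}/10$-net of $B_{\rho+1}$. For each pair of net points, choose a sequence of pairs converging to it along which $D^{\xi_n}$ converges to the value of $D^{\xi_c}$. Suppose that $|z-w|\ge3e^{-t_1}$. For $n$ large, uniformly in $z$ and $w$, one of these pairs has one point surrounded by $P_z$ and the other by $P_w$. Any path between the two points meets both circuits. Hence
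\[
D^{\xi_n}(P_z,P_w)\le D^{\xi_c}(z,w)+3\eta .
\]
If $|z-w|<3e^{-t_1}$, we pass through the circuit around a third point at distance $6e^{-t_1}$ from $z$. In both cases $D^{\xi_n,\delta_n}\le D^{\xi_c}+C\eta$ on $B_\rho\times B_\rho$, with limiting probability at least $1-2\eta$. As $\eta$ is arbitrary, the proof is complete.
\end{proof}

\end{document}
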